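\documentclass[onecolumn,pre,notitlepage]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rb}{\bar\rho}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Order parameter distribution of the quantum Sherrington-Kirkpatrick spin glass
and the absence of an ergodic region}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study analytically the order parameter distribution of the Sherrington-Kirkpatrick (SK)
model in a transverse field $\Gamma$. Simulations have suggested a low-temperature spin glass
region in which this distribution loses its tail and shrinks to a single peak. We prove that
no such region exists at any temperature $T>0$. Every limiting distribution of the overlap is
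either concentrated at zero or has a tail reaching down to zero. We first show that the
equilibrium self-overlap is invariant under imaginary time translations, which reduces the
quantum Parisi formula to a scalar one. We then find that every nontrivial Parisi distribution
has a continuous, strictly positive density near the origin. Replica symmetry is therefore
broken continuously in the entire spin glass phase. We also show that, for coupling strength
$J$, this phase contains the region $\Gamma<J\tanh(\Gamma/T)$ and is contained in the region
$\Gamma\le 2J\tanh(\Gamma/T)$.
\end{abstract}
\maketitle

\section{Introduction}

Below its critical temperature the classical SK model~\cite{sk} has many equilibrium states.
In Parisi's solution~\cite{parisi} the distribution $P(|q|)$ of the overlap of two replicas
consists of a peak and of a tail which reaches $q=0$. Ray, Chakrabarti and
Chakrabarti~\cite{ray} proposed that tunneling induced by a transverse field could remove this
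tail while the spin glass order survives. Mukherjee~\cite{mukherjee}, reviewing the simulations
of Ref.~\cite{mrc}, concluded that this happens in an ``ergodic'' low-temperature part of the
spin glass phase, where $P(0)$ extrapolates to zero and $P(|q|)$ to a delta function at a
nonzero overlap. Numerical solutions of the replica equations~\cite{goldschmidt,young,kiss}
point to the opposite conclusion.

The rigorous results have not decided the question. Leschke, Manai, Ruder and Warzel~\cite{lmrw}
proved that the mean square overlap is positive in weak fields, up to $\Gamma\approx0.328J$ as
$T\to0$ (see also Ref.~\cite{itoi}). They noted that this does not exclude the ergodic scenario.
The overlap is known to vanish for $T>J$~\cite{lrrs} and, by recent work of Manai and
Warzel~\cite{mw3}, for $\Gamma>4J\tanh(\Gamma/T)$. The free energy obeys a Parisi formula with
an operator-valued order parameter~\cite{ab,mw1}. This formula becomes scalar if the
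self-overlap is invariant under time translations, which has remained a
conjecture~\cite{mw1,mw2}. For a modified, self-overlap-corrected model the scalar formula and
the phase boundary $\Gamma=J\tanh(\Gamma/T)$ were obtained in Ref.~\cite{mw2}. At $\Gamma=0$
continuous replica symmetry breaking was proved by Zhou~\cite{zhou} near the critical
temperature and by Lopatto~\cite{lopatto} at all lower temperatures. The overlap distribution
of unperturbed classical models is treated in Ref.~\cite{aronow}.

We settle the question for the unmodified quantum model at every $T>0$ and $\Gamma>0$.
In Sec.~\ref{s:time} we prove the conjectured translation invariance and show that the
effective single-spin problem is ferromagnetic (Result~A). In Sec.~\ref{s:parisi} we find that
every equilibrium phase is either paramagnetic or has a Parisi distribution with $P(0)>0$
(Result~B). In Sec.~\ref{s:gibbs} we show that the tail is present in the overlap distribution
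of the Gibbs state itself, which is the quantity measured in simulations (Result~C).
In Sec.~\ref{s:location} we narrow the rigorous low-temperature window for the critical field
from $[0.328J,4J]$ to $[J,2J]$ (Result~D).

Our treatment of the Parisi functional follows Refs.~\cite{ac,jt,zhou,lopatto}, where gaps in
the support are tested against the optimality conditions. Lopatto's proof starts from the
explicit function $\log\cosh h$. Its quantum counterpart is not explicit, and we use instead a
new inequality which needs only the concavity of the single-spin magnetization.

\section{Models}\label{s:model}

The Hamiltonian of $N$ spins is
\begin{equation}
H=-\sum_{i<j}J_{ij}\sigma_i^z\sigma_j^z-\Gamma\sum_i\sigma_i^x ,
\end{equation}
where the $J_{ij}$ are independent centered Gaussian variables of variance $J^2/N$. We fix
$T=1/\beta>0$ and $\Gamma>0$ and write $\theta=\beta^2J^2$, $\gamma=\beta\Gamma$.

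For infinite Trotter number each spin becomes a path $\sigma_i(t)=\pm1$ on the circle $\T$ of
unit length. A free path has the law $\nu$: its initial sign is uniform, and it flips at the
points of a Poisson process of rate $\gamma$, conditioned to have an even number of points.
We denote $L^2$ scalar products and norms by $(\cdot,\cdot)$ and $\|\cdot\|$. Then
\begin{equation}
Z=\frac{{\rm Tr}\,e^{-\beta H}}{(2\cosh\gamma)^N}=\int e^{U}d\nu^N,\qquad
U=\beta\sum_{i<j}J_{ij}(\sigma_i,\sigma_j).
\end{equation}
The thermal average over independent replicas is $\langle\cdot\rangle$ and the disorder average
is $\E$. The time average of a path is $m=(\sigma,1)$. For replicas $a,b$ we define
\begin{equation}
R^{ab}(s,t)=\frac1N\sum_i\sigma^a_i(s)\sigma^b_i(t),\qquad
q^{ab}=\iint R^{ab}=\frac1N\sum_i m_i^am_i^b .
\end{equation}
After adding an irrelevant Gaussian constant to $U$, its covariance is
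$\theta N\|R^{12}\|^2/2$.

We call an event \emph{negligible} if its probability under $\E\langle\cdot\rangle$ decays
exponentially in $N$. By Gaussian concentration, a deviation of size $\eps N$ of any of our
log-partition functions from its mean is negligible. Negligible events stay negligible under
two changes of the action. One is the addition of a term whose maximal modulus exceeds $\eps N$
only with negligible probability, for every $\eps>0$. The other is the addition of an
independent Gaussian process of variance at most $V=o(N)$, which by Jensen's inequality
multiplies $n$-replica probabilities by at most $e^{2n^2V}$.

\emph{Equilibrium phases.} For a symmetric kernel $\rho(s,t)$ let $\rb=\iint\rho$ and
$d\nu_\rho=e^{\theta(\sigma,\rho\sigma)/2}d\nu$. The \emph{pinned state}
$\langle\cdot\rangle_\rho$ is defined by the partition function
\begin{equation}\label{pinned}
Z_\rho=\int e^{U-\theta N\|R^{11}-\rho\|^2/4}\,d\nu^N
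=e^{-\theta N\|\rho\|^2/4}\int e^{U-\E U^2/2}\,d\nu_\rho^N .
\end{equation}
This is the self-overlap correction of Refs.~\cite{chen,mw1}. Since $\|R\|^2$ is convex, the
interpolation of Ref.~\cite{gt} shows that $\E\log Z_\rho$ is superadditive in $N$. Hence
$G(\rho)=\lim N^{-1}\E\log Z_\rho$ exists. It is continuous in $L^2$.

The total number $n$ of flips obeys $\langle e^{n}\rangle\le e^{(e-1)\gamma N}$, because the
factor $e^n$ replaces $\Gamma$ by $e\Gamma$. So $n>(2\gamma+1)N$ is negligible. The
self-overlaps of all other configurations have uniformly bounded variation, and therefore lie
in a compact set $\cK\subset L^2(\T^2)$ of symmetric kernels bounded by one. We have
$Z_\rho\le Z$ and, for any one-replica event $A$,
\begin{equation}\label{ball}
\big\langle 1_A\,1\{\|R^{11}-\rho\|<\delta\}\big\rangle\le
e^{\theta N\delta^2/4}\,\frac{Z_\rho}{Z}\,\langle1_A\rangle_\rho .
\end{equation}
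Covering $\cK$ by finitely many small balls, we get
\begin{equation}
p=\lim N^{-1}\E\log Z=\max_{\cK}G .
\end{equation}
We call the maximizers \emph{equilibrium phases}. They form a compact set $\cM$, and by
Eq.~(\ref{ball}) the event ${\rm dist}(R^{11},\cM)>\eps$ is negligible. We do not assume that
$\cM$ is a single point.

For $\rho\in\cM$ the event $Z/Z_\rho>e^{\eps N}$ is negligible. Hence \emph{every event which
is negligible in the Gibbs state is negligible in the pinned state}. By Eq.~(\ref{pinned}),
the event $\|R^{11}-\rho\|>\eps$ is negligible there too.

\emph{The Parisi functional.} Let $[\cdot]_{q,h}$ be the single-spin average associated with
\begin{equation}
\phi_q(h)=\log\int e^{hm-\theta qm^2/2}\,d\nu_\rho .
\end{equation}
For a probability measure $\mu$ on $[0,1]$ put $x(q)=\mu([0,q])$ and
$q_*=\max{\rm supp}\,\mu$. With $u_k=\partial_h^ku$ we define
\begin{gather}
\partial_qu+\frac\theta2\big(u_2+x(q)u_1^2\big)=0,\qquad u(1,h)=\phi_1(h),\label{pde}\\
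\cP(\rho,\mu)=u(0,0)+\frac\theta4\int q^2d\mu-\frac\theta4\|\rho\|^2 .
\end{gather}
For $q\ge q_*$ the function $e^u$ solves the heat equation, so that $u(q,\cdot)=\phi_q$.
The local field is the diffusion
\begin{equation}
dY_q=\theta x(q)u_1(q,Y_q)\,dq+\sqrt\theta\,dW_q,\qquad Y_0=0,
\end{equation}
and we write $S(q)=\E u_1(q,Y_q)^2$.

We use the following facts from Refs.~\cite{ac,jt}. They are stated there for $\log\cosh h$,
and their proofs apply unchanged to $\phi_1$, which is even and strictly convex, with
$|\phi_1'|<1$ and bounded higher derivatives. The solution $u$ is even in $h$ and continuous in
$\mu$. The $u_k$, $k\ge1$, are bounded and continuous, with $|u_1|<1$ and $u_2>0$. The
functional $\cP(\rho,\cdot)$ has a unique minimizer $\mu_\rho$, the \emph{Parisi distribution}.
Its first variation is
\begin{equation}\label{variation}
\delta\cP=\frac\theta2\int f\,d(\delta\mu),\qquad f(q)=\int_q^1\big(S(s)-s\big)ds .
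\end{equation}

Along $Y$, It\^o's formula gives
\begin{equation}\label{ito}
du_1=\sqrt\theta u_2\,dW,\quad
du_2=\sqrt\theta u_3\,dW-\theta xu_2^2\,dq,\quad
du_3=\sqrt\theta u_4\,dW-3\theta xu_2u_3\,dq .
\end{equation}
By Eq.~(\ref{pde}) the Girsanov exponent of $Y$ equals $\int x\,du$. After an integration by
parts, the density of $Y$ on $[0,q']$ with respect to the driftless motion is
\begin{equation}\label{girsanov}
\exp\int_{[0,q']}\big[u(q',Y_{q'})-u(q,Y_q)\big]\,\mu(dq).
\end{equation}

\section{Study of the imaginary time dependence of the overlaps}\label{s:time}

\emph{The overlap of two replicas.} We begin with a bound in the spirit of Gaussian
domination~\cite{dls}. Let $A=\sum_iv_i\sigma_i^z$ with $v_i=\pm1$. Then
$e^{\lambda A}He^{-\lambda A}=H'+iB$, where $B$ is Hermitian and $H'$ is $H$ with $\Gamma$
replaced by $\Gamma\cosh2\lambda$. For $\tau=s'-s\in[0,1]$, the Trotter formula and the H\"older
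inequality for traces give
\begin{equation}
\big\langle e^{\lambda(A(s)-A(s'))}\big\rangle
=\frac{{\rm Tr}\,e^{-\tau\beta(H'+iB)}e^{-(1-\tau)\beta H}}{{\rm Tr}\,e^{-\beta H}}
\le\Big(\frac{{\rm Tr}\,e^{-\beta H'}}{{\rm Tr}\,e^{-\beta H}}\Big)^{\tau}
\le e^{N\gamma(\cosh2\lambda-1)} .
\end{equation}
We take for $v$ the second replica at time $t$ and choose $|\lambda|$ small. It follows that
$|R^{12}(s,t)-R^{12}(s',t)|>\eps$ has exponentially small probability, uniformly in the times.
The same holds in the second argument. Integrating over the times and using Markov's
inequality, we find that
\begin{equation}\label{static}
\|R^{12}-q^{12}\|>\eps\quad\text{and}\quad\Big|\int R^{12}(t,t)\,dt-q^{12}\Big|>\eps
\quad\text{are negligible.}
\end{equation}
In particular the equal-time overlap used in Ref.~\cite{mukherjee} has the same limiting
distributions as $q^{12}$.

From now on $\rho\in\cM$ and $\mu=\mu_\rho$. Equation~(\ref{static}) carries over to the pinned
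state, where the classical cavity method then applies. In Appendix-A we obtain
\begin{equation}\label{formula}
p=G(\rho)=\cP(\rho,\mu_\rho),
\end{equation}
together with two further facts.

(F1) For every $k$ and $\eps>0$, the event that $k$ replicas have all self-overlaps within
$\eps$ of $\rho$ and all mutual overlaps $q^{ab}$ within $\eps$ of $q_*$ is not negligible in
the Gibbs state.

(F2) For a bounded function $F$ of one path let $\omega_\rho(F)=\E[F]_{q,Y_q}$, which is the
same for all $q\ge q_*$. The event $|N^{-1}\sum_iF(\sigma_i)-\omega_\rho(F)|>\eps$ is negligible
in the pinned state.

Applying (F2) to quadratic forms in $\sigma$, we get the self-consistency equation
\begin{equation}\label{sc}
\rho(s,t)=\E\,[\sigma(s)\sigma(t)]_{q_*,Y_{q_*}} .
\end{equation}
So $\rho$ is continuous. In Appendix-B we deduce from Eq.~(\ref{sc}) that $\rho$ is real
analytic on the connected set $\{s\ne t\}\subset\T^2$. Consequently, two equilibrium phases
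which agree on $I\times I$, for some interval $I$, are equal.

\emph{The self-overlap.} We now combine this unique continuation with a reflection, as Lopes
did for variational problems~\cite{lopes}. Let $I=[t_0,t_0+\frac12]$ and let $\Theta$ be the
reflection $t\mapsto2t_0-t$. Given the spins at the two ends of $I$, the restrictions to $I$ of
a configuration and of its reflection are independent and identically distributed. Hence a real
function $F$ of the spins in $I$ satisfies
\begin{equation}\label{rp}
\langle F\,\Theta F\rangle\ge\langle F\rangle^2\ge0 .
\end{equation}
Fix $\eps>0$. By unique continuation and compactness there is $\delta\in(0,\eps)$ such that
$\rho'\in\cM$ and $\|\rho'-\rho\|_{I\times I}\le2\delta$ imply $\|\rho'-\rho\|\le\eps$. Outside
a negligible event, $\|R^{11}-\rho\|_{I\times I}\le\delta$ therefore implies
$\|R^{11}-\rho\|\le2\eps$.

Let $\chi\ge0$ be bounded and supported in $I$, with $\int\chi=1$. Put $w_i=(\chi,\sigma_i^1)$
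and $v=k^{-1}\sum_{a=2}^{k+1}m^a$, and consider the event
\begin{equation}
A=\Big\{\|R^{11}-\rho\|_{I\times I}\le\delta,\quad \frac{v\cdot w}N\ge q_*-2\eps,\quad
\frac{|v|^2}N\le q_*+\eps+\frac1k\Big\}.
\end{equation}
By (F1) and Eq.~(\ref{static}), $A$ is not negligible. It involves the first replica only
through the times in $I$. We let $\Theta$ act on that replica alone. By Eq.~(\ref{rp}) and
Jensen's inequality, $A\cap\Theta A$ is not negligible either. On this event, up to a
negligible part, $R^{11}$ is within $2\eps$ of both $\rho$ and $\Theta\rho$. Since $\eps$ is
arbitrary, $\rho=\Theta\rho$. Reflections generate all translations, so $\rho$ depends only on
$s-t$.

Next we apply Eq.~(\ref{rp}) to $F=1_A(w_i-v_i)$ and sum over $i$:
\begin{equation}
\E\big\langle1_{A\cap\Theta A}\,N^{-1}(w-v)\cdot(\Theta w-v)\big\rangle\ge0 .
\end{equation}
On $A\cap\Theta A$, up to a negligible part, the normalized scalar product is at most
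\[
(\chi,\rho\,\Theta\chi)+2\eps\|\chi\|^2-2(q_*-2\eps)+q_*+\eps+1/k .
\]
This number must therefore be nonnegative. We let $\eps\to0$ and $k\to\infty$, and then
concentrate $\chi$ at a point $s$. This gives $\rho(s,\Theta s)\ge q_*$. Any two times are
exchanged by some reflection, so we have proved the following.

\medskip\noindent\textbf{Result A.} \emph{Every equilibrium phase $\rho$ is translation
invariant, satisfies $\rho(s,t)\ge q_*$ for all $s,t$, and gives the free energy through the
scalar formula $p=\min_\mu\cP(\rho,\mu)$.}\medskip

The weight in $\phi_{q_*}$ is $\exp[hm+\theta(\sigma,K\sigma)/2]\,d\nu$ with $K=\rho-q_*\ge0$.
It is thus a Trotter limit of Ising systems with ferromagnetic pair couplings. The
Griffiths-Hurst-Sherman inequality~\cite{ghs} states that their magnetization is concave in a
positive field:
\begin{equation}\label{ghs}
\phi_{q_*}'''(h)\le0\qquad(h\ge0).
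\end{equation}

\section{Study of the Parisi distribution in the spin glass phase}\label{s:parisi}

By Eq.~(\ref{ito}),
\begin{equation}\label{derivs}
S'=\theta\,\E u_2^2,\qquad S''=\theta^2\,\E\big[u_3^2-2xu_2^3\big],\qquad
S'''=\theta^3\,\E\big[u_4^2-12xu_2u_3^2+6x^2u_2^4\big].
\end{equation}
The second formula holds almost everywhere, and the third on intervals where $x$ is constant.
By Eq.~(\ref{variation}), every point of the support of $\mu$ minimizes $f$. Since $S(0)=0$ and
$S(1)<1$, this gives
\begin{equation}\label{opt}
S(q)=q,\qquad S'(q)\le1\qquad(q\in{\rm supp}\,\mu).
\end{equation}
Equations~(\ref{sc}) and (\ref{opt}) give $\E u_2(q_*,Y_{q_*})=\rb-q_*$, so that $q_*<\rb$.
Integrating $d\E u_2/dq=-xS'$ by parts, we obtain
\begin{equation}\label{chi}
u_2(0,0)=\rb-\int q\,d\mu .
\end{equation}

The origin belongs to the support, as in Ref.~\cite{ac}. Otherwise $x=0$ below the smallest
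support point $q_1>0$. There $S''=\theta^2\E u_3^2>0$, because the bounded increasing function
$u_1$ is not affine. Then $S(0)=0$ and $S(q_1)=q_1$ force $S'(q_1)>1$, against Eq.~(\ref{opt}).

We call $\rho$ \emph{paramagnetic} if $\mu_\rho=\delta_0$ and \emph{glassy} otherwise. Let
$\rho$ be glassy. Since $u_3(q,0)=0$, we may stop the last equation of (\ref{ito}) when $Y$
reaches zero. For $q\le q_*$ and $h>0$ this gives
\begin{equation}\label{fk}
u_3(q,h)=\E\Big[\phi_{q_*}'''(Y_{q_*})\,e^{3\theta\int_q^{q_*}xu_2}\,
1\{Y>0\text{ on }[q,q_*]\}\;\Big|\;Y_q=h\Big]\le0 .
\end{equation}
The function $\phi_{q_*}'''$ is strictly negative on some compact interval of positive fields,
since $\phi_{q_*}'$ is not affine. A Brownian motion started at small $h>0$ stays in a fixed
bounded interval $(0,L)$ and ends in that compact interval with probability at least $ch$.
The density (\ref{girsanov}) is bounded below on such paths. Hence $u_3(0,h)\le-c'h$, and
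\begin{equation}\label{u4}
u_4(0,0)<0 .
\end{equation}

We next show that the origin is not an isolated point of the support. Suppose that the next
point is $q_1>0$, so that $x=x_0>0$ on $[0,q_1)$. Put
\[
g(y)=x_0\sqrt{\theta q_1}\;u_1\big(q_1,\sqrt{\theta q_1}\,y\big).
\]
This function is increasing, and by Eq.~(\ref{fk}) it is concave for $y\ge0$. By
Eq.~(\ref{girsanov}), $y=|Y_{q_1}|/\sqrt{\theta q_1}$ has a density proportional to
$\exp(-y^2/2+\int_0^yg)$. In Appendix-C we prove that in this situation
\begin{equation}\label{key}
\E g^2<\max\big\{\E g'^2,\ (\E\,yg)^2\big\}.
\end{equation}
By Eq.~(\ref{ito}), $\E[u_2+x_0u_1^2]$ is constant on $[0,q_1]$. An integration by parts
therefore gives $\E\,yg=\E[g'+g^2]=x_0\theta q_1u_2(0,0)$. With $a=x_0^2\theta q_1^2$ we find
\[
\E g^2=a,\qquad \E g'^2=aS'(q_1)\le a,\qquad(\E\,yg)^2=aS'(0)\le a ,
\]
which contradicts Eq.~(\ref{key}).

The continuous function $\E[u_4^2-12u_2u_3^2]$ is positive at $q=0$ by Eq.~(\ref{u4}). We can
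now choose a support point $q_0>0$ such that it is positive on $[0,q_0]$. Suppose that
$(q',q'')\subset(0,q_0)$ is a gap of the support. Then $S'$ is strictly convex on the gap and at
most one at its ends. So $S'<1$ inside, which contradicts $S(q'')-S(q')=q''-q'$. Hence
$[0,q_0]$ lies in the support. There $S(q)=q$, and $S''=0$ yields the relation
\begin{equation}\label{xq}
x(q)=\frac{\E u_3^2}{2\,\E u_2^3}\qquad(0\le q<q_0),
\end{equation}
familiar from the classical model~\cite{sommers,ac}. It holds at every such $q$ because $x$ is
right continuous. So $x$ is continuous with $x(0)=0$, and then it is continuously
differentiable by Eq.~(\ref{ito}). At $q=0$ we have $d\E u_3^2/dq=\theta u_4(0,0)^2$, while
$S'(0)=1$ means $u_2(0,0)=\theta^{-1/2}$. With Eq.~(\ref{chi}) we arrive at the following.

\medskip\noindent\textbf{Result B.} \emph{A paramagnetic phase satisfies $\beta J\rb\le1$.
The Parisi distribution of a glassy phase has a continuous density $P(q)$ on an interval
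$[0,q_0)$, and}
\begin{equation}\label{resB}
P(0)=\tfrac12(\beta J)^5\,u_4(0,0)^2>0,\qquad \beta J\Big(\rb-\int q\,d\mu_\rho\Big)=1 .
\end{equation}
\emph{In particular, no glassy phase is replica symmetric or has finitely many steps of replica
symmetry breaking.}

\section{Study of the order parameter distribution in the Gibbs state}\label{s:gibbs}

In Appendix-A the measure $\mu_\rho$ arises as the overlap distribution of a pinned and weakly
perturbed system. We now return to the Gibbs state of $H$. The idea is that the magnetization of
a quantum spin saturates only algebraically, so that large local fields $h$ probe overlaps of
order $1/h$. For a free spin $\int e^{hm}d\nu=\cosh\sqrt{h^2+\gamma^2}/\cosh\gamma$, and the
remaining weight in $\phi_{\rb}$ lies between $e^{-\theta}$ and $e^{\theta}$. Hence, uniformly in
$\rho\in\cM$ and with $h_+=\max(h,0)$,
\begin{equation}\label{saturation}
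c\,(1+h_+)^{-2}\le1-\phi_{\rb}'(h)=[1-m]_{\rb,h}\le C\,(1+h_+)^{-2}.
\end{equation}

Let $z^a(t)=\beta\sum_{j\ge2}J_{1j}\sigma^a_j(t)$ be the field on the first spin in replica $a$,
and $h^a=(z^a,1)$. Let $\langle\cdot\rangle_c$ be the Gibbs state of the other spins, and
$\cZ=\int e^{(z,\sigma)}d\nu\ge1$. Two-replica averages take the form
\begin{equation}\label{cavity}
\E\langle F\rangle=\E\,\frac{\big\langle\iint F\,e^{(z^1,\sigma)+(z^2,\sigma')}\,
d\nu(\sigma)\,d\nu(\sigma')\big\rangle_c}{\langle\cZ\rangle_c^2}.
\end{equation}
Removing one spin changes the overlaps by $O(1/N)$ and preserves negligibility. The fields have
bounded moments by Eq.~(\ref{cavity}). So any subsequence has a further one along which
\[
(R^{11},R^{22},q^{12},h^1,h^2,m_1^1,m_1^2)\to(\rho,\rho',q,h,h',m,m')
\]
in distribution. Here $\rho,\rho'$ are random elements of $\cM$. We derive four properties of
this limit.

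(i) \emph{Given $(\rho,\rho',q,h,h')$, the variable $m$ is distributed according to
$[\cdot]_{\rb,h}$, and likewise $m'$ with $\rho',h'$.} To see this, replace $(z^1,\sigma)$ in
Eq.~(\ref{cavity}) by $h^1m+\frac\theta2[(\sigma,R^{11}\sigma)-q^{11}m^2]$, and similarly for the
second replica. In the Gaussian integral over the $J_{1j}$, either exponential produces a
prefactor and a shift of all fields. The two prefactors have the ratio
$\exp\theta[(\sigma,R^{12}\sigma')-q^{12}mm']$. The two shifts of $z^a$ differ by
$\theta R^{a1}(\sigma-m)+\theta R^{a2}(\sigma'-m')$. For a third replica, which is the one
entering the denominator, this difference tends to zero by Eq.~(\ref{static}). For $a=1,2$ only
its time average enters $F$, and that tends to zero by Eq.~(\ref{static}) and translation
invariance. Since $\cZ\ge1$ and $\|z\|$ has bounded exponential moments, the replacement changes
$\E\langle F\rangle$ by $o(1)$ for bounded Lipschitz $F$. After the replacement the claim can be
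read off.

(ii) \emph{Given $\rho$, the field $h$ is independent of $q$ and has the law of $Y_{\rb}$.}
By (F2) and Eq.~(\ref{ball}), any limit of the pair $(R^{11},N^{-1}\sum_iF(\sigma_i^1))$ has the
form $(\rho,\omega_\rho(F))$. By the symmetry between sites, the law of $m$ given $(\rho,q)$ is
thus its law under $\omega_\rho$. Comparison with (i) shows that
\[
\E\big[e^{\lambda h-\phi_{\rb}(h)}\,\big|\,\rho,q\big]=\E\,e^{\lambda Y_{\rb}-\phi_{\rb}(Y_{\rb})}
\]
for $\lambda$ in a dense subset of $(-1,1)$. Here we use $\Gamma>0$, for which the values of $m$
fill this interval. The uniqueness of Laplace transforms proves the claim. By
Eq.~(\ref{girsanov}) the density of $h$ is proportional to
\begin{equation}\label{density}
e^{-h^2/2\theta\rb+\phi_{\rb}(h)}D(h),\qquad
D(h)=\E_B\exp\Big[-\int u\big(s,sh/\rb+B_s\big)\,\mu_\rho(ds)\Big],
\end{equation}
where $B$ is a Brownian bridge of variance rate $\theta$ on $[0,\rb]$.

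(iii) \emph{For almost every $h$ we have $\E[qm'\,|\,\rho,h]=-\rb D'(h)/D(h)$.} Let $F$ be smooth
with compact support and $\Phi$ bounded and continuous. Gaussian integration by parts in the
$J_{1j}$ gives
\[
\E\langle\Phi(R^{11})h^1F(h^1)\rangle=\theta\,\E\big\langle\Phi(R^{11})\big\{q^{11}F'(h^1)
+F(h^1)\big[(1,R^{11}\sigma_1^1)-(1,R^{12}\sigma_1^2)\big]\big\}\big\rangle+O(1/N).
\]
In the limit, $\E[hF|\rho]=\theta\,\E[\rb F'+F(\rb m-qm')|\rho]$. We replace $m$ by
$\phi_{\rb}'(h)$ according to (i), and integrate $F'$ by parts with the density (\ref{density}).
This gives the claim.

(iv) \emph{The variable $\xi=h'-qh/\rb$ satisfies $\E[\xi^2\,|\,\rho,q,h]\le C$.} Fix the two
configurations of the other spins and their couplings. By Eq.~(\ref{cavity}), the vector
$(\sqrt NJ_{1j}/J)_j$ then has a standard Gaussian density multiplied by $e^{L}$, where $L$ has
Lipschitz constant $4\sqrt\theta$. The variable $h^2-q^{12}h^1/q^{11}$, with the overlaps taken
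over $j\ge2$, is at most $\sqrt\theta$ times a component $y$ of this vector in a direction
orthogonal to $m^1$. Conditionally on the orthogonal components, which fix $h^1$, we have
$\E y^2=1+\E[y\,\partial_yL]\le1+4(\theta\,\E y^2)^{1/2}$. This bounds $\E y^2$, and the bound
passes to the limit by Fatou's lemma.

We now evaluate both sides of (iii) for large $h$. By (i), the conditional mean of $\sgn(q)m'$
is the magnetization in the field $\sgn(q)h'\ge|q|h-|\xi|$. Using Eq.~(\ref{saturation}),
Chebyshev's inequality with (iv), and the independence in (ii), we get for $h>0$
\begin{equation}\label{upper}
0\le\E\big[|q|\,\big|\,\rho\big]+\rb\frac{D'(h)}{D(h)}
\le C\,\E\Big[\frac{|q|}{(1+|q|h)^2}\,\Big|\,\rho\Big].
\end{equation}
On the other hand, differentiation of Eq.~(\ref{density}) gives
\begin{equation}\label{lower}
\int s\,d\mu_\rho+\rb\frac{D'(h)}{D(h)}
=\int s\,\tilde\E\big[1-u_1(s,sh/\rb+B_s)\big]\,\mu_\rho(ds)
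\ge c\int\frac{s\,\mu_\rho(ds)}{(1+sh)^2},
\end{equation}
where $\tilde\E$ is the bridge average with the weight in Eq.~(\ref{density}). To justify the
inequality, note that the density of $\tilde\E$ lies between $ce^{-\max|B|}$ and $Ce^{\max|B|}$,
because $|u_1|\le1$. So $\max|B|\le1$ has probability bounded below, uniformly in $h$. Moreover
$1-u_1(s,y)=\E[1-\phi'_{\rb}(Y_{\rb})|Y_s=y]$, and $Y_{\rb}\le y+\theta$ with probability at
least $1/2$. Equation~(\ref{saturation}) now gives the bound.

The same representation shows that the middle term of Eq.~(\ref{lower}) vanishes as
$h\to\infty$, and so does the right side of Eq.~(\ref{upper}). Hence
\begin{equation}\label{mean}
\E\big[|q|\,\big|\,\rho\big]=\int s\,d\mu_\rho .
\end{equation}
Thus Eqs.~(\ref{upper}) and (\ref{lower}) bound the same quantity. With $\eps=1/h$ we obtain
\[
\E\Big[\frac{|q|}{(|q|+\eps)^2}\,\Big|\,\rho\Big]\ge c_\rho\int\frac{s\,\mu_\rho(ds)}{(s+\eps)^2},
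\qquad c_\rho>0 .
\]
For a glassy phase the last integral is asymptotic to $P(0)\log(1/\eps)$, by Result~B. For a
paramagnetic phase $q=0$, by Eq.~(\ref{mean}). We average over $\rho$ with Fatou's lemma.

\medskip\noindent\textbf{Result C.} \emph{Let $\zeta$ be any subsequential limit of the
disorder-averaged distribution of $|q^{12}|$ in the Gibbs state of $H$. Then either
$\zeta=\delta_0$ or}
\begin{equation}\label{resC}
\liminf_{\eps\to0}\frac1{\log(1/\eps)}\int\frac{q\,\zeta(dq)}{(q+\eps)^2}>0 .
\end{equation}
\emph{The first case holds if all equilibrium phases are paramagnetic. If all are glassy, the
second case holds and $\beta J\,\E\langle q^{11}-|q^{12}|\rangle\to1$.}\medskip

If $\zeta$ has a density which is continuous at the origin, the left side of Eq.~(\ref{resC}) is
its value there. In general Eq.~(\ref{resC}) implies $\limsup_{\eps\to0}\zeta((0,\eps])/\eps>0$.
In particular $\zeta$ is never a delta function at a nonzero overlap.

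\section{Location of the spin glass phase}\label{s:location}

The free moments of $m$ follow from $\int e^{hm}d\nu$:
\[
m_2=\int m^2d\nu=\frac{\tanh\gamma}\gamma,\qquad
m_4=\int m^4d\nu=\frac{3(\gamma-\tanh\gamma)}{\gamma^3}.
\]
Let $\rho$ be paramagnetic. Then $\rho\ge0$, and by Eq.~(\ref{sc}) it is the two-point function
of $\nu_\rho$. By Griffiths' inequality~\cite{griffiths}, correlations increase with
ferromagnetic couplings. So $\rho$ is at least the free correlation
$\cosh[\gamma(1-2|s-t|)]/\cosh\gamma\ge1/\cosh\gamma$. With $\kappa=\theta/(2\cosh\gamma)$, a
second use of this inequality gives
\[
\frac1{\beta J}\ge\rb\ge\frac{\int m^2e^{\kappa m^2}d\nu}{\int e^{\kappa m^2}d\nu}
\ge\frac{m_2+\kappa m_4}{1+\kappa m_2}.
\]
The last step holds because $e^{\kappa m^2}/(1+\kappa m^2)$ increases with $m^2$.

Now let $\rho$ be glassy. Let $y(\lambda)$ be the mean of $m^2$ for the weight
$e^{\lambda\theta(\sigma,K\sigma)/2}d\nu$. Lebowitz' inequality~\cite{lebowitz} states that the
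fourth cumulants of a ferromagnet in zero field are nonpositive. With translation invariance it
gives $y'\le\theta(\rb-q_*)y^2$. Since $y(0)=m_2$ and $y(1)=u_2(q_*,0)$,
\[
\frac1{m_2}\le\frac1{u_2(q_*,0)}+\theta(\rb-q_*).
\]
Further, $u_4(q,0)\le0$ for $q\le q_*$ by Eq.~(\ref{fk}). So Eq.~(\ref{pde}) gives
$\partial_q[1/u_2(q,0)]\le\theta x(q)$. We integrate over $[0,q_*]$ and use Eqs.~(\ref{chi}) and
(\ref{resB}):
\[
\frac1{m_2}\le\frac1{u_2(0,0)}+\theta\Big(\rb-\int q\,d\mu\Big)=2\beta J .
\]

\medskip\noindent\textbf{Result D.} \emph{All equilibrium phases are paramagnetic if
$\Gamma>2J\tanh(\Gamma/T)$. All are glassy if}
\begin{equation}\label{resD}
\beta J\,\frac{m_2+\kappa m_4}{1+\kappa m_2}>1,
\end{equation}
\emph{and in particular if $\Gamma<J\tanh(\Gamma/T)$.}\medskip

At $\Gamma=J$, condition (\ref{resD}) reads $\kappa(\gamma m_4-m_2)>1-\tanh\gamma$. It follows
from $2\gamma-3>2e^{-\gamma}$, and so holds for all $T\le J/2$. Hence Eq.~(\ref{resC}) holds at
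all four points classified as ergodic in Table~I of Ref.~\cite{mukherjee}, namely
$(T,\Gamma)=(0.10,0.70)$, $(0.10,1.00)$, $(0.15,1.00)$ and $(0.20,1.00)$ with $J=1$.

\section{Summary and Discussion}

At every positive temperature, spin glass order in the quantum SK model comes with continuous
replica symmetry breaking and with a tail of the order parameter distribution down to zero
overlap. The ergodic region proposed in Refs.~\cite{mukherjee,mrc} is therefore absent in the
thermodynamic limit.

The tail is nevertheless thin at low temperature. Since $q_*<\rb$, Eq.~(\ref{resB}) gives
$\mu_\rho([0,q_*-\delta])\le T/(J\delta)$. This may explain why it appeared to vanish in
extrapolations from $N\le240$. The sum rule in Result~C involves only quantities available in a
path integral simulation, and could serve as a test of such extrapolations.

Several questions remain open. We have not shown that the equilibrium phase is unique, that the
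support of $\mu_\rho$ is the whole interval $[0,q_*]$, or that $\zeta$ coincides with
$\mu_\rho$. The phase boundary is located only between the two curves of Result~D. Our results
concern equilibrium with $N\to\infty$ at fixed $T>0$. They do not cover the ground state at
finite $N$, or the annealing and relaxation times measured in Ref.~\cite{mukherjee}.

\section*{Appendix-A: The scalar Parisi formula}

\emph{Upper bound.} We apply Guerra's interpolation~\cite{guerra,panchenko} to the last integral
in Eq.~(\ref{pinned}). For discrete $\mu$, take the Ruelle cascade whose overlaps
$q_{\alpha\alpha'}$ have the law $\mu$. Couple each $m_i$ to a Gaussian field of covariance
$\theta q_{\alpha\alpha'}$, and use a compensating field of covariance
$\theta Nq_{\alpha\alpha'}^2/2$. From every Gaussian term subtract half of its variance. The
derivative of the interpolating free energy is then
$-\frac\theta4\E\langle\|R^{12}-q_{\alpha\alpha'}\|^2\rangle\le0$. Hence
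$G(\rho)\le\cP(\rho,\mu)$, and by continuity this holds for all $\mu$. The argument is valid for
any finite single-spin measure in place of $\nu_\rho$.

\emph{Lower bound.} Let $\rho\in\cM$. We follow the Aizenman-Sims-Starr scheme~\cite{ass} as
presented in Secs.~3.2, 3.5 and 3.6 of Ref.~\cite{panchenko}. Add to the pinned action the term
$N^{1/3}\sum_{k\ge1}2^{-k}c_kg_k$, where $c_k\in[1,2]$ and the $g_k$ are independent Gaussian
processes of covariance $(q^{12})^k$. This changes neither $G(\rho)$ nor the negligible events.
In particular $q^{11}\to\rb$, which is all that the derivation of the Ghirlanda-Guerra
identities requires of the self-overlap. One can then choose a subsequence and coefficients
$c_k=c_k(N)$ with two properties. The array $(q^{ab})$ converges in law to an array which
satisfies these identities, and
\begin{equation}\label{ass}
G(\rho)+\frac\theta4\|\rho\|^2\ge\lim\Big\{
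\E\log\Big\langle\int e^{(z,\sigma)-\theta(\sigma,R^{11}\sigma)/2}d\nu_\rho\Big\rangle'
-\E\log\big\langle e^{y-\theta\|R^{11}\|^2/4}\big\rangle'\Big\}.
\end{equation}
Here $\langle\cdot\rangle'$ is the perturbed pinned state, with $U$ multiplied by
$\sqrt{N/(N+1)}$ in the last integral of Eq.~(\ref{pinned}). The cavity fields are
\[
z(t)=\sqrt{\theta/N}\sum_ig'_i\sigma_i(t),\qquad
y=\sqrt{\theta/2}\,N^{-1}\sum_{i,j}g'_{ij}(\sigma_i,\sigma_j),
\]
with new standard Gaussian variables $g'$.

The only additional step is to make these fields static. Call the first integral in
Eq.~(\ref{ass}) $X$, and let $\tilde X=\exp\phi_{q^{11}}((z,1))$. The Gaussian average gives
\[
\E\big(\langle X-\tilde X\rangle'\big)^2=\E\Big\langle\iint\Big[e^{\theta(\sigma,R^{12}\sigma')}
-e^{\theta m(1,R^{12}\sigma')}-e^{\theta(\sigma,R^{12}1)m'}+e^{\theta q^{12}mm'}\Big]
d\nu_\rho\,d\nu_\rho\Big\rangle' .
\]
This is at most $C\,\E\langle\|R^{12}-q^{12}\|\rangle'$, which tends to zero by
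Eq.~(\ref{static}). Both $\langle X\rangle'$ and $\langle\tilde X\rangle'$ have bounded negative
moments by Jensen's inequality. So $X$ may be replaced by $\tilde X$ under the logarithm. The
same computation allows us to replace $(\sigma_i,\sigma_j)$ by $m_im_j$ in $y$, and
$\|R^{11}\|$ by $q^{11}$.

The right side of Eq.~(\ref{ass}) is now the cavity functional of a scalar model. It is
continuous in the law of $(q^{ab})$, by Theorem~1.3 of Ref.~\cite{panchenko}. An overlap array
which obeys the Ghirlanda-Guerra identities is nonnegative and ultrametric, and it is a limit of
Ruelle cascades whose overlap laws converge to the law $\mu$ of $q^{12}$ (Chapter~2 of
Ref.~\cite{panchenko}). On a cascade the functional equals
$u(0,0)+\frac\theta4\int q^2d\mu$. Therefore $G(\rho)\ge\cP(\rho,\mu)$. Together with the upper
bound this shows that $\mu=\mu_\rho$ and proves Eq.~(\ref{formula}).

\emph{Proof of} (F1). In the limiting array, let $\pi_k$ be the probability that all overlaps of
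$k$ replicas exceed $q_*-\eps$. Ultrametricity and the Ghirlanda-Guerra identities give
$\pi_{k+1}=\pi_k(\pi_2+k-1)/k$, and $\pi_2>0$. So the event in (F1) has probability bounded below
in $\langle\cdot\rangle'$ along the subsequence. It cannot be negligible in the Gibbs state,
since it would then be negligible in $\langle\cdot\rangle'$.

\emph{Proof of} (F2). Apply the upper bound to the measure $e^{\lambda F}d\nu_\rho$ with
$\mu=\mu_\rho$, and subtract Eq.~(\ref{formula}). By Eq.~(\ref{pde}), $\partial_\lambda u(q,Y_q)$
is a martingale at $\lambda=0$, equal to $[F]_{q,Y_q}$ for $q\ge q_*$. Hence
\[
\limsup_{N\to\infty}N^{-1}\E\log\big\langle e^{\lambda\sum_iF(\sigma_i)}\big\rangle_\rho
\le\lambda\,\omega_\rho(F)+o(\lambda).
\]
Gaussian concentration and the exponential Chebyshev inequality, with small $\lambda$ of either
sign, give (F2).

\section*{Appendix-B: Analyticity of the self-overlap}

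We use Angenent's parameter method~\cite{angenent}. For small $\lambda\in\mathbb R^3$ let
\[
\psi(t)=t+\lambda_0+\lambda_1\cos2\pi t+\lambda_2\sin2\pi t,\qquad
\rho_\lambda(s,t)=\rho(\psi(s),\psi(t)).
\]
We keep $q_*$ and the law of $h=Y_{q_*}$ fixed, and change the time variable in Eq.~(\ref{sc}).
This gives $\rho_\lambda=\Psi(\lambda,\rho_\lambda)$, where
\[
\Psi(\lambda,\varrho)(s,t)=\E_h\frac{\int\sigma(s)\sigma(t)\,w\,d\nu}{\int w\,d\nu},\qquad
w=e^{h(\sigma,\psi')+\frac\theta2(\sigma\psi',(\varrho-q_*)\sigma\psi')}
\prod_{\text{flips }t_k}\psi'(t_k).
\]

The map $\Psi$ is bounded and holomorphic on a complex neighborhood of $(0,\rho)$ in
$\mathbb C^3\times C(\T^2)$, with values in $C(\T^2)$. Only the denominator needs attention.
Let $|\psi'-1|\le\frac12$ and $\|\varrho-\rho\|_\infty\le1$. Since $\int\psi'=1$, we have for
$h>0$
\[
e^{-h}|w|\le C\,2^{n}\,e^{-h|\{t:\,\sigma(t)=-1\}|},
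\]
where $n$ is the number of flips. As $h\to\infty$, the contribution to $e^{-h}\int w\,d\nu$ of
all paths other than $\sigma\equiv1$ thus vanishes uniformly. The contribution of
$\sigma\equiv1$ is bounded away from zero. The case $h\to-\infty$ is symmetric. For the
remaining bounded range of $h$ it suffices to shrink the neighborhood.

The derivative of $\Psi$ in $\varrho$ at $(0,\rho)$ is an integral operator. Its kernel is the
continuous function $\frac\theta2\E_h{\rm Cov}(\sigma(s)\sigma(t),\sigma(s')\sigma(t'))$. Choose
an operator $L$ whose kernel is a trigonometric polynomial within $\frac12$ of this function.
Then $\varrho\mapsto\varrho-\Psi(\lambda,\varrho)+L\varrho$ has an invertible derivative at
$(0,\rho)$, and it maps $\rho_\lambda$ to $L\rho_\lambda$. The function
$\lambda\mapsto L\rho_\lambda$ is analytic, because a change of variables moves $\psi$ onto the
kernel of $L$. Also $\lambda\mapsto\rho_\lambda$ is continuous in $C(\T^2)$. By the analytic
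implicit function theorem it is therefore analytic near $\lambda=0$. For $s\ne t$ the affine map
$\lambda\mapsto(\psi(s),\psi(t))$ has rank two. So $\rho$ is analytic near $(s,t)$.

\section*{Appendix-C: Proof of inequality (\ref{key})}

The notation here is independent of the main text. Let $g\not\equiv0$ be smooth on $[0,\infty)$,
with $g$ and $g'$ bounded, $g(0)=0$ and $g'\ge0$. We need only that $r=g/y$ is nonincreasing,
which follows from concavity. Let $\E$ refer to the density
$p(y)\propto\exp(-y^2/2+\int_0^yg)$ on $y>0$. Put
\[
a=\E g^2,\quad\chi=\E\,yg,\quad\ell=\E y,\quad v=\E y^2=1+\chi,\quad
\bar r=\frac\chi v,\quad s=1-\frac{\chi^2}{va},
\]
\[
Q(y)=\int_y^\infty y'p(y')\,dy',\quad t(y)=\frac1{Q(y)}\int_y^\infty gp,\quad
t_0=t(0),\quad n=\frac{t_0}{\bar r},\quad D=\int Qy^2r'^2dy .
\]
The function $t(y)$ is an average of $r$ over $(y,\infty)$, so it is nonincreasing. From
$p'=(g-y)p$ we get $p=(1-t)Q$, and hence $t_0<1$. From $g'^2=y^2r'^2+(yr^2)'$ we get
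$D=\int Qg'^2dy-a$.

Suppose that Eq.~(\ref{key}) fails, that is, $\chi^2\le a$ and $\E g'^2\le a$. Then
\begin{equation}\label{c0}
s\ge\bar r,\qquad D\le\frac{a\,t_0}{1-t_0}.
\end{equation}

\emph{Step 1.} The function $t_0y-g$ has mean zero and changes sign at most once, from negative
to positive. As $g$ is nondecreasing, $\E[g(t_0y-g)]\ge0$. Thus $a\le t_0\chi$, which means
$s\le1-1/n$. With $s\ge\bar r$ we have
\begin{equation}\label{c1}
a\le t_0\chi,\qquad t_0\le n-1 .
\end{equation}

\emph{Step 2.} The ratio $Q/p$ is nonincreasing. Choose $y_0$ with $y_0^2=3Q(y_0)/p(y_0)$, and
set $k=r-r(y_0)$ and $\psi=y^2-y_0^2$. Then $(y^2-3Q/p)/\psi\ge1$. The pointwise inequality
$k'^2\ge\psi'(k^2/\psi)'$ and an integration by parts give
\[
D\ge2\int y^2p\,k^2\,\frac{y^2-3Q/p}{\psi}\,dy\ge2\,\E\big(g-r(y_0)y\big)^2\ge2sa .
\]
By Eq.~(\ref{c0}), $2\bar r\le t_0/(1-t_0)$. So $n\ge2(1-t_0)\ge2(2-n)$, and $n\ge4/3$.

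\emph{Step 3.} Let $\mathbb P_1$ and $\mathbb P_2$ have the densities $yp/\ell$ and $y^2p/v$, so
that $t_0=\E_1r$ and $\bar r=\E_2r$. Define $z(y)$ by $Q=\ell e^{-z^2/2}$. Under $\mathbb P_1$
the variable $z$ has the density $ze^{-z^2/2}$. We have $zz'=y(1-t)$, and $1-t$ is
nondecreasing. Integration gives $z^2\le y^2(1-t)$, that is, $z\le yz'$. Hence $y/z$ is
nonincreasing. Chebyshev's association inequality gives $\chi\ge\ell\,\E g=t_0\ell^2$.
Therefore, with two independent samples from $\mathbb P_1$,
\[
n\le\frac v{\ell^2}=\E_1[y]\,\E_1[1/y]=\E_1\cosh\log\frac{y_1}{y_2}
\le\E_1\cosh\log\frac{z_1}{z_2}=\frac\pi2<\frac53 .
\]

\emph{Step 4.} Under $\mathbb P_2$ the variable $z$ has a density $\eta f_0$, where
$f_0=\sqrt{2/\pi}\,z^2e^{-z^2/2}$ and $\eta\propto y/z$ is nonincreasing. It follows that
$\int_z^\infty\eta f_0\le\min\{1,\eta(z)\}\int_z^\infty f_0$, and so
\[
\Delta(z):=\int_z^\infty\eta f_0-e^{-z^2/2}\le\sqrt{\eta(z)}\,\Delta_0(z),\qquad
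\Delta_0(z):=\int_z^\infty f_0-e^{-z^2/2}\ge0 .
\]
Write $\dot r=dr/dz\le0$. We have $t_0-\bar r=\int(-\dot r)\Delta\,dz$, which is positive by
Step~2. Since $Qz'^2=p\,yz'/z\ge p$, we also have $D\ge v\int\dot r^2\eta f_0\,dz$. The
Cauchy-Schwarz inequality gives
\begin{equation}\label{c4}
(t_0-\bar r)^2\le C_0\,\frac Dv,\qquad C_0=\int_0^\infty\frac{\Delta_0^2}{f_0}\,dz .
\end{equation}

To compute $C_0$, note that it is the supremum of $(\int\dot r\Delta_0)^2/\int\dot r^2f_0$ over
all functions $r$. Expand the odd function $zr(|z|)$ and the function $\sgn z$ in orthonormal
Hermite polynomials, with coefficients $k_j$ and $s_j$ for odd $j$. Then
$\int\dot r^2f_0=\sum_j(j-1)k_j^2$ and $-\int\dot r\Delta_0=\sum_{j\ge3}k_js_j/s_1$. The
identity $\sum_js_j^2w^j=\frac2\pi\arcsin w$ now yields
\[
C_0=\sum_{j\ge3}\frac{s_j^2}{(j-1)s_1^2}=\int_0^1\frac{\arcsin w-w}{w^2}\,dw
=1+\log2-\frac\pi2<\frac18 .
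\]

Combining Eqs.~(\ref{c0}), (\ref{c1}) and (\ref{c4}), we get
\[
8(n-1)^2\le\frac{n\,t_0}{1-t_0}\le\frac{n(n-1)}{2-n},
\]
that is, $8(n-1)(2-n)\le n$. But Steps 2 and 3 place $n$ in $[4/3,5/3]$, where
$8(n-1)(2-n)\ge16/9>n$. This contradiction proves Eq.~(\ref{key}).

\end{document}
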